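\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ham}{\operatorname{Ham}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\wG}{\widehat G}
\newcommand{\wF}{\widehat F}

\title[Homoclinic points and positive entropy]{Homoclinic points and positive entropy for $C^\infty$ generic Hamiltonian diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

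\begin{document}

\begin{abstract}
We prove that, for a $C^\infty$ generic Hamiltonian diffeomorphism of any closed symplectic manifold, every hyperbolic periodic point of period at least two has a transverse homoclinic point. We deduce that the topological entropy is positive on a $C^\infty$ open and dense set of Hamiltonian diffeomorphisms, except possibly on certain manifolds with dimension divisible by four, minimal Chern number one and no odd rational homology. The homoclinic orbits are found by Floer theory, for almost every parameter of an explicit family of perturbations.
\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be a diffeomorphism of a compact manifold, and let $r(n,\delta)$ be the largest number of orbit segments of length $n$ that can be told apart at scale $\delta$. The topological entropy of $f$ is
$$
h(f)=\lim_{\delta\to0}\limsup_{n\to\infty}\frac1n\log r(n,\delta).
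$$
The usual way to bound it from below is to find a {\it homoclinic point} of a hyperbolic periodic point $p$. This is a point of $W^s(o(p))\cap W^u(o(p))$ outside the orbit $o(p)$. If the intersection is transverse, the Birkhoff--Smale theorem gives a horseshoe, and so $f$ and all its $C^1$ perturbations have positive entropy.

Poincar\'e expected homoclinic points to be the rule in conservative dynamics. In the $C^1$ topology this was confirmed by Takens \cite{Takens} and Xia \cite{Xia}. In the $C^\infty$ topology it has been confirmed on surfaces. Here we establish the generic existence of homoclinic points in the $C^\infty$ topology for Hamiltonian diffeomorphisms in every dimension (Theorems \ref{homoclinic} and \ref{almost}), and we deduce the generic positivity of entropy (Theorem \ref{entropy}).

Throughout, $(M,\omega)$ is a closed connected symplectic manifold of dimension $2d\geq2$, and $\Ham(M)$ is its group of Hamiltonian diffeomorphisms with the $C^\infty$ topology. If $H^1(M;\R)=0$, this is the identity component of the group of symplectic diffeomorphisms. The {\it minimal Chern number} $N\geq0$ is defined by $c_1(\pi_2(M))=N\Z$.

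\subsection{Lower estimates for topological entropy}
Our starting point is the following result, due to Newhouse \cite{Newhouse} for surfaces and to Catalan and Tahzibi \cite{CT} in higher dimensions. It was refined by Buzzi, Crovisier and Fisher \cite{BCF}.

\begin{theorem}[Newhouse, Catalan--Tahzibi]
If a $C^1$ generic symplectic diffeomorphism is not Anosov, then its entropy is at least the smallest positive Lyapunov exponent of each of its hyperbolic periodic points.
\end{theorem}

The proof in \cite{CT} starts from the homoclinic points given by Xia's theorem and modifies them by perturbations that are small only in the $C^1$ topology. Some of the phenomena found there do not survive in higher regularity. For instance, the generic maps of \cite{CT} that are not Anosov have no symbolic extension, whereas every $C^{1+\alpha}$ map has one by recent work of Luo and Yang \cite{LY}.

In the $C^\infty$ topology the first question is whether the entropy is generically positive at all. Horseshoes appear generically near a periodic point with eigenvalues on the unit circle; see Zehnder \cite{Zehnder} and Contreras \cite{Contreras}. The difficulty is the case in which all periodic points are hyperbolic. On surfaces it was overcome by Pixton \cite{Pixton} for the sphere, by Oliveira \cite{Oliveira} for the torus, and by Le Calvez and Sambarino \cite{LS} in general.

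\begin{theorem}[Le Calvez--Sambarino]
For a $C^\infty$ generic area preserving diffeomorphism of a closed surface, every hyperbolic periodic point has a transverse homoclinic point.
\end{theorem}

These proofs depend on planar topology. We are not aware of any closed symplectic manifold of dimension greater than two on which positive entropy was known to be $C^\infty$ dense in $\Ham(M)$.

We call $M$ {\it exceptional} if all of the following hold: $d$ is even, $N=1$, the odd Betti numbers of $M$ vanish, and some $A\in\pi_2(M)$ satisfies $\omega(A)>0$ and $c_1(A)>0$. Thus tori, complex projective spaces and Grassmannians, Calabi--Yau manifolds, aspherical manifolds, spin manifolds and all manifolds of dimension $2$ modulo $4$ are not exceptional. The blow-ups of $\CP^2$ are exceptional.

\begin{mainthm}\label{entropy}
If $M$ is not exceptional, the diffeomorphisms with a transverse homoclinic point form an open and dense subset of $\Ham(M)$. In particular, $h(f)>0$ on a $C^\infty$ open and dense set.

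For arbitrary $M$, there is a residual subset of $\Ham(M)$ in which every $f$ either has a transverse homoclinic point or has finitely many periodic points, all of them fixed and hyperbolic.
\end{mainthm}

On non-exceptional manifolds, a generic Hamiltonian diffeomorphism was known to have infinitely many periodic points, by work of Ginzburg and G\"urel \cite{GG09,GG19} and Sugimoto \cite{Sugimoto}. We obtain an exponential lower bound. We also obtain the positivity of barcode entropy, an invariant from Floer theory which is surveyed in \cite{CGGM}.

\begin{corollary}
If $M$ is not exceptional, every $f$ in an open and dense subset of $\Ham(M)$ satisfies
$$
\limsup_{n\to\infty}\frac1n\log\#\{\text{hyperbolic fixed points of }f^n\}>0.
$$
If $M$ is also monotone, then $f$ has positive barcode entropy.
\end{corollary}

\begin{proof}
By Theorem \ref{entropy} we may assume that $f$ has a horseshoe, which gives the first claim. On a closed monotone manifold, the barcode entropy is at least the entropy of any locally maximal hyperbolic set \cite[Theorem B]{CGG}.
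\end{proof}

We have not been able to exclude the second alternative of Theorem \ref{entropy} on exceptional manifolds. A positive answer to the next question would do so.

\begin{question}
On an exceptional manifold, does a generic Hamiltonian diffeomorphism have a periodic point that is not fixed?
\end{question}

\subsection{Homoclinic points}
The main ingredient of Theorem \ref{entropy} holds on every closed symplectic manifold. A hyperbolic periodic point $p$ of $f\in\Ham(M)$ is called {\it admissible} if one of the following holds:
\begin{itemize}
\item[(i)] its minimal period is at least two;
\item[(ii)] it is fixed and, for some Hamiltonian $H$ generating $f$, its trajectory is contractible and has Conley--Zehnder index different from $0$ modulo $2N$.
\end{itemize}

\begin{mainthm}\label{homoclinic}
For every $M$ there is a residual subset $\mathcal R\subset\Ham(M)$ such that every admissible hyperbolic periodic point of every $f\in\mathcal R$ has a transverse homoclinic point. If $M=\CP^d$ with its standard form, this applies to all hyperbolic periodic points.
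\end{mainthm}

\begin{question}
Does the same hold for the remaining hyperbolic fixed points? Are homoclinic points generically dense in $W^s(o(p))\cup W^u(o(p))$, as they are in the $C^1$ topology?
\end{question}

\subsection{Monotone perturbations}
The perturbation that creates the homoclinic point is explicit. Let $\T=\R/\Z$, let $H:\T\times M\to\R$ generate $f$, and let $p$ be an admissible hyperbolic periodic point. In case (ii), take $H$ as in the definition. Let $\Gamma\subset\T\times M$ be the closed trajectory through $(0,p)$. By hyperbolicity, $\Gamma$ has a compact neighborhood $K$ which contains no other complete trajectory of $H$. Choose any smooth function
\begin{equation}\label{V}
V:\T\times M\to[0,\infty)\quad\text{with}\quad V^{-1}(0)=K.
\end{equation}
Let $f_\eps$ be the time-one map of $H_\eps=H+\eps V$. Since $H_\eps=H$ near $\Gamma$, the set $o(p)$ is a hyperbolic periodic orbit of every $f_\eps$.

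\begin{mainthm}\label{almost}
For Lebesgue almost every $\eps\in\R$, the point $p$ has a homoclinic point for $f_\eps$.
\end{mainthm}

The idea is the following. As $\eps$ varies, the action of a periodic trajectory changes at a speed equal to the integral of $V$ along it. The iterates of $\Gamma$ have speed zero. If there is no homoclinic point, all other trajectories of large period $n$ have large speed. On the other hand, $f_\eps^n$ and $f_\eps^{n+1}$ are at a Hofer distance bounded independently of $n$. We show that a motionless generator of the Floer complex of $f_\eps^n$ must therefore have a slow counterpart for $f_\eps^{n+1}$. Admissibility ensures that $\Gamma$ cannot be this counterpart.

\begin{remark}
Several ingredients have a history. Obtaining compactness for almost every parameter from monotonicity is Struwe's method \cite{Struwe}. Positive perturbations of actions are the basis of the $C^\infty$ closing lemmas of Irie \cite{Irie} and Asaoka--Irie \cite{AI} in low dimensions. Homoclinic orbits were obtained as limits of long periodic orbits in variational settings, for example by Tanaka \cite{Tanaka}. The comparison of nearby iterates by continuation maps was used by G\"urel \cite{Gurel} to produce periodic orbits. Ginzburg and G\"urel \cite{GG14} showed that a hyperbolic fixed point forces infinitely many periodic orbits on $\CP^d$ and some other manifolds.
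\end{remark}

Section 2 contains definitions and two perturbation lemmas. In Section 3 we state the main technical proposition and derive the three theorems from it. The proposition is proved in Section 4. In Section 5 we give an example showing that ``almost every'' cannot be replaced by ``every'' in Theorem \ref{almost}.

\section{Hyperbolic periodic points and local perturbations}

\subsection{Preliminary definitions}
A {\it Hamiltonian} is a smooth function $H:\T\times M\to\R$. Its vector field is given by $\omega(X_H,\cdot)=dH_t$, and its flow from time $0$ is denoted by $\phi_H^t$. We identify a trajectory $x(t)$ with the curve $(t,x(t))$ in $\T\times M$. A $1$-periodic trajectory $x$ is {\it nondegenerate} if $\det(\Id-D\phi^1_H(x(0)))\neq0$, and the sign of this determinant is its {\it parity}. The Hamiltonian is nondegenerate if all its $1$-periodic trajectories are.

By Ono's theorem \cite{Ono}, the flux group of $M$ is discrete. Hence $\Ham(M)$ is a Baire space, and two $C^1$ close elements of $\Ham(M)$ differ by a $C^1$ small Hamiltonian isotopy.

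A contractible nondegenerate trajectory has a Conley--Zehnder index $\mu(x)\in\Z/2N\Z$. We use the usual normalization, in which a small maximum or minimum of an autonomous Hamiltonian has index $\pm d$. The following facts are standard.
\begin{itemize}
\item[(I1)] The index is constant along nondegenerate deformations. If $x$ is hyperbolic, its $n$-th iterate has index $n\mu(x)$ \cite{SZ}.
\item[(I2)] If $H$ is nondegenerate and $H_i(M;\Q)\neq0$, then $H$ has a contractible $1$-periodic trajectory of index $i-d$ modulo $2N$. This follows from the isomorphism between Floer homology and the homology of $M$ \cite{FO,Pardon}.
\item[(I3)] Composing the flow with a loop of Hamiltonian diffeomorphisms shifts all indices by twice the Maslov index of the loop, modulo $2N$ \cite{Seidel}.
\end{itemize}
In particular, the continuation of an admissible point under a small perturbation in $\Ham(M)$ is admissible.

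We call $f$ {\it elementary} if, at each periodic point, the eigenvalues of the derivative at the period can be listed as $\lambda_1^{\pm1},\dots,\lambda_d^{\pm1}$ with no relation $\prod\lambda_j^{m_j}=1$, $m\in\Z^d\setminus\{0\}$. By Robinson's theorem \cite{Robinson}, whose proof uses only local Hamiltonian perturbations, the elementary diffeomorphisms form a residual subset of $\Ham(M)$.

\subsection{Two perturbation lemmas}
Both lemmas are classical in substance; compare \cite{Zehnder,Contreras}. We prove them in the form we need.

\begin{lemma}\label{transverse}
If a hyperbolic periodic point $p$ of $f\in\Ham(M)$ has a homoclinic point, then every neighborhood of $f$ contains some $g$, equal to $f$ near $o(p)$, for which $p$ has a transverse homoclinic point.
\end{lemma}

\begin{proof}
Let $z$ be the homoclinic point. Choose a Darboux ball $B$ centered at $z$ whose closure avoids $o(p)$ and the other points of the orbit of $z$. The spaces $T_zW^u$ and $T_zW^s$ are Lagrangian, so there are linear symplectic maps arbitrarily close to the identity which make the first transverse to the second. Cutting off a quadratic Hamiltonian, we realize such a map as $D\psi(z)$, where $\psi\in\Ham(M)$ is supported in $B$, fixes $z$, and is arbitrarily $C^\infty$ close to the identity. For $g=\psi\circ f$ the orbit of $z$ is unchanged. So is the germ of $W^s$ at $z$, while the germ of $W^u$ is replaced by its image under $\psi$.
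\end{proof}

\begin{lemma}\label{elliptic}
If $f\in\Ham(M)$ is elementary and has a non-hyperbolic periodic point, then every neighborhood of $f$ contains a diffeomorphism with a hyperbolic periodic point of minimal period at least two.
\end{lemma}

\begin{proof}
It suffices to find a $C^r$ small perturbation for each fixed $r$. Let $q$ be the given point, $k$ its period, and $A=Df^k(q)$. Write $T_qM=E^c\oplus E^h$, where $E^c\neq0$ corresponds to the eigenvalues of modulus one and $E^h$ to the others. In action-angle coordinates $(\theta,I)$ on $E^c$, the map $A$ is $\theta\mapsto\theta+\alpha$ with $\alpha_1$ irrational.

Since $A$ is diagonalizable, the Birkhoff normal form gives Darboux coordinates at $q$ in which $f^k$ agrees to order $r+1$ with $\Phi=A\circ\phi_P^1$. Here $P$ is an $A$-invariant polynomial without terms of degree at most two. As $f$ is elementary, $P$ is a polynomial in the products $\xi_j\eta_j$ of the complex eigencoordinates associated with $\lambda_j$ and $\lambda_j^{-1}$. So $\Phi$ preserves $E^c$ and acts there by
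$$
(\theta,I)\mapsto(\theta+\varpi(I),I),\qquad\varpi(0)=\alpha.
$$
Cutting off a generating function of $\Phi\circ f^{-k}$ in a small ball, we obtain a $C^r$ small Hamiltonian perturbation after which $f^k=\Phi$ near $q$.

Fix $I_0$ with small positive coordinates, so that the torus $\{I=I_0\}\subset E^c$ lies in this neighborhood and $\varpi_1(I_0)\notin\Z$. Along the torus, $D\Phi$ preserves $E^c$ and therefore its symplectic orthogonal $E^h$. If $I_0$ is small enough, the restrictions to $E^h$ are so close to $A|E^h$ that all their products are hyperbolic.

Now compose with the time-one map of $\beta\cdot I$, cut off outside a fixed neighborhood of the torus. Choose $\beta$ arbitrarily small with $\varpi(I_0)+\beta$ rational. Then the torus consists of periodic points of period at least two. At such a point, the derivative at the period is hyperbolic on $E^h$ and has the form $\left(\begin{smallmatrix}\Id&B\\0&\Id\end{smallmatrix}\right)$ on $E^c$.

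Finally, compose with a Hamiltonian diffeomorphism supported near one point of this orbit, which fixes the point and has derivative $\operatorname{diag}(e^{\tau}\Id,e^{-\tau}\Id)$ on $E^c$ and $\Id$ on $E^h$. The orbit becomes hyperbolic, and this last perturbation tends to the identity in $C^\infty$ as $\tau\to0$.
\end{proof}

\section{Homoclinic points and entropy of Hamiltonian diffeomorphisms}

Let $H$, $p$, $\Gamma$, $K$ and $V$ be as in Theorem \ref{almost}, and let $k$ be the minimal period of $p$. For $n\geq1$ define
$$
v_n(\eps)=\inf\int_0^{l}V(t,x(t))\,dt,
$$
where the infimum is over $l\in\{n,n+1\}$ and all $l$-periodic trajectories $x$ of $H_\eps$ which do not lie in $\Gamma$. The period $l$ need not be minimal, and $\inf\emptyset=\infty$.

Since $V\geq0$ vanishes on $K$, we have $X_{H_\eps}=X_H$ on $K$. So each of these trajectories leaves $K$, and its integral is positive. A limit of such trajectories meets the complement of the interior of $K$, so it does not lie in $\Gamma$ either. By compactness, $v_n:\R\to(0,\infty]$ is lower semicontinuous.

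The following estimate is proved in Section 4.

\begin{proposition}[Main Technical Proposition]\label{main}
For every interval $[a,b]$ there is $C>0$ such that
$$
\int_a^b v_n(\eps)\,d\eps\leq C\quad\text{for every positive multiple $n$ of $k$.}
$$
\end{proposition}

\subsection{Proof of Theorem \ref{almost}}
By Proposition \ref{main} and Fatou's lemma, $\liminf_n v_n(\eps)<\infty$ for almost every $\eps$. Fix such an $\eps$. There are a constant $C'$ and periodic trajectories $x_i$ of $H_\eps$, not in $\Gamma$, with periods $l_i\to\infty$ and
$$
\int_0^{l_i}V(t,x_i(t))\,dt\leq C'.
$$
After integer shifts of time, there are $t_i\in[0,1]$ with $(t_i,x_i(t_i))\notin K$. A subsequence of $(x_i)$ converges, uniformly on bounded intervals, to a trajectory $x:\R\to M$ of $H_\eps$. It meets the complement of the interior of $K$, so it is disjoint from $\Gamma$. Every bounded interval is shorter than $l_i$ for large $i$, and therefore
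$$
\int_{-\infty}^{\infty}V(t,x(t))\,dt\leq C'.
$$

The integrand is uniformly continuous, so it tends to zero as $t\to\pm\infty$. Thus the $\alpha$-limit and $\omega$-limit sets of $x$ in $\T\times M$ are contained in $V^{-1}(0)=K$. They consist of complete trajectories of $H_\eps$ in $K$, which are trajectories of $H$. By the choice of $K$, both sets equal $\Gamma$. Hence $x(0)$ is a homoclinic point of $p$ for $f_\eps$. \hfill$\square$

\subsection{Proof of Theorem \ref{homoclinic}}
Fix $k\geq1$ and consider the set of pairs $(f,p)$ in which $p$ is an admissible hyperbolic point of $f$ of minimal period $k$. Near each of its elements, this set is the graph of a continuation $g\mapsto p(g)$, defined on an open set $\mathcal U\subset\Ham(M)$. Since $\Ham(M)\times M$ is separable and metrizable, countably many of these graphs cover all pairs, for all $k$.

For each graph, let $\mathcal G$ be the set of $g\in\mathcal U$ for which $p(g)$ has a transverse homoclinic point. It is open. It is also dense in $\mathcal U$: apply Theorem \ref{almost} to $g$ and $p(g)$ with $\eps$ small, and then apply Lemma \ref{transverse}. So $\mathcal G\cup(\Ham(M)\setminus\overline{\mathcal U})$ is open and dense. The intersection $\mathcal R$ of these countably many sets has the required property.

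On $\CP^d$ all trajectories are contractible and $N=d+1\geq2$. The loop
$$
[z_0:z_1:\dots:z_d]\mapsto[e^{2\pi it}z_0:z_1:\dots:z_d]
$$
has Maslov index $\pm1$ modulo $N$. If a hyperbolic fixed point has index $0$ for one Hamiltonian generating $f$, then by (I3) it has index $\pm2\not\equiv0$ for another. So every hyperbolic periodic point is admissible. \hfill$\square$

\subsection{Proof of Theorem \ref{entropy}}
Let $\mathcal T$ be the open set of diffeomorphisms with a transverse homoclinic point, and let $\mathcal E$ be the residual set of elementary ones. By Theorem \ref{almost} and Lemma \ref{transverse}, no diffeomorphism in the open set $\Ham(M)\setminus\overline{\mathcal T}$ has an admissible point.

Let $f\in\mathcal E\setminus\overline{\mathcal T}$. By Lemma \ref{elliptic}, all periodic points of $f$ are hyperbolic. As they are not admissible, they are fixed, and hence finite in number. This proves the second statement, with the residual set $\mathcal E\setminus\partial\mathcal T$.

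We claim that such an $f$ exists only if $M$ is exceptional. Any Hamiltonian generating $f$ is nondegenerate, and all its contractible $1$-periodic trajectories have index $0$. By (I2),
$$
i\equiv d\pmod{2N}\quad\text{whenever }H_i(M;\Q)\neq0.
$$
This applies to $i=0$ and $i=2$. So $N=1$, $d$ is even, and the odd Betti numbers vanish. Moreover, Ginzburg and G\"urel \cite{GG19} proved that a closed symplectic manifold which carries a Hamiltonian diffeomorphism with finitely many periodic orbits has a class $A\in\pi_2(M)$ with $\omega(A)>0$ and $c_1(A)>0$. The claim follows.

If $M$ is not exceptional, then $\mathcal E\subset\overline{\mathcal T}$, and so $\mathcal T$ is dense. \hfill$\square$

\section{Floer homology: proof of Proposition \ref{main}}

We first recall the Floer theory that we use. Let
$$
\Lambda_0=\Big\{\sum_i a_iT^{e_i}:\ a_i\in\Q,\ e_i\geq0,\ e_i\to\infty\Big\}
$$
be the Novikov ring. An element with nonzero constant term is a unit. Fix an $\omega$-compatible almost complex structure $J$.

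For a nondegenerate Hamiltonian $G$, the Floer complex $(CF(G),\partial)$ is the free $\Lambda_0$-module generated by all $1$-periodic trajectories of $G$, contractible or not. We write $\langle z,x\rangle$ for the coefficient of the generator $x$ in $z$. The {\it type} of a generator consists of its free homotopy class, its parity and, if it is contractible, its index in $\Z/2N\Z$.

Let $G^-\leq G^+$ be nondegenerate. Fix a smooth nondecreasing function $\chi:\R\to[0,1]$, equal to $0$ for $s\leq0$ and to $1$ for $s\geq1$. The {\it continuation map} $CF(G^-)\to CF(G^+)$ counts solutions $u:\R\times\T\to M$ of
\begin{equation}\label{floer}
\partial_su+J\big(\partial_tu-X_{(1-\chi(s))G^-+\chi(s)G^+}(t,u)\big)=0
\end{equation}
going from a trajectory $x^-$ of $G^-$ to a trajectory $x^+$ of $G^+$. Each solution has weight $T^{E(u)}$, where
\begin{align}
E(u)&=\int u^*\omega+\int_0^1G^+(t,x^+)\,dt-\int_0^1G^-(t,x^-)\,dt\label{top}\\
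&=\iint|\partial_su|^2\,ds\,dt+\iint\chi'(s)\,(G^+-G^-)(t,u)\,ds\,dt.\label{geo}
\end{align}
The moduli spaces are compactified by {\it broken solutions}. These consist of one solution of \eqref{floer}, finitely many Floer trajectories of $G^-$ and $G^+$, and holomorphic spheres. Their energy is the sum of the nonnegative energies of the components. We need the following properties.

\begin{itemize}
\item[(F1)] The differential changes the parity. Continuation maps are $\Lambda_0$-linear chain maps and preserve the type.
\item[(F2)] If $G^0\leq G^1\leq G^2$, the composition of the two continuation maps is homotopic to the continuation map from $G^0$ to $G^2$. The chain homotopy is $\Lambda_0$-linear and changes the parity.
\item[(F3)] Adding constants to the Hamiltonians changes neither the complexes nor equation \eqref{floer}. By \eqref{top}, adding the same constant to $G^-$ and $G^+$ leaves the continuation map unchanged, and adding $e\geq0$ to $G^+$ alone multiplies it by $T^e$.
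\item[(F4)] The coefficient of $T^Ex^+$ in the image of $x^-$ is zero if there is no broken solution of energy $E$ from $x^-$ to $x^+$. It is $\pm1$ if there is exactly one, and it is unbroken and regular.
\end{itemize}

On a general closed symplectic manifold these properties rest on the virtual fundamental chains of Pardon \cite{Pardon}; the formulation over $\Lambda_0$ is that of Varolgunes \cite[Section 3]{Varolgunes}. The construction is the same in every free homotopy class. On semipositive manifolds, such as tori and $\CP^d$, the classical construction \cite{HS} suffices. There $J$ has to be perturbed, and the proof below is unchanged if these perturbations tend to zero as $m\to\infty$ in Lemma \ref{steps}.

The proof has three steps.
\begin{itemize}
\item[Step 1.] We cut a monotone family into small pieces and show that, on each piece, the continuation map is divisible by a definite power of $T$ except on the motionless generators.
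\item[Step 2.] We apply this to $f_\eps^n$ and $f_\eps^{n+1}$. Up to a bounded power of $T$, a continuation map of the first family factors through one of the second.
\item[Step 3.] We evaluate this factorization on the generator given by $p$.
\end{itemize}

\subsection*{Step 1}
We prove the following lemma.

\begin{lemma}\label{steps}
Let $G_\eps=G_0+\eps W$, $\eps\in[a,b]$, be Hamiltonians with $W\geq0$. Let $S$ be a finite, possibly empty, set of nondegenerate $1$-periodic trajectories of $G_0$ near which $W$ vanishes. Let $w:[a,b]\to(0,\infty)$ be continuous, and assume that
$$
\int_0^1W(t,x(t))\,dt>w(\eps)
$$
for every $\eps$ and every $1$-periodic trajectory $x\notin S$ of $G_\eps$. For an integer $m$ put $\Delta=(b-a)/m$ and $\eps_j=a+j\Delta$.

If $m$ is large enough, there are nondegenerate Hamiltonians $\wG_0\leq\dots\leq\wG_m$, equal to $G_0$ near the trajectories in $S$, with $|\wG_j-G_{\eps_j}|\leq1/2$ and the following property. Modulo $T^{w(\eps_j)\Delta/2}$, the continuation map $\kappa_j:CF(\wG_j)\to CF(\wG_{j+1})$ satisfies
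\begin{equation}\label{step}
\kappa_jx\equiv\pm x\ \text{ for }x\in S,\qquad\kappa_jx\equiv0\ \text{ for every other generator }x.
\end{equation}
\end{lemma}

\begin{proof}
The trajectories in $S$ are isolated among the $1$-periodic trajectories of $G_\eps$. So the others form a compact set, and each of them passes through $\{W>0\}$. By the usual transversality argument, there are arbitrarily $C^\infty$ small functions $R_j$, supported in a compact subset of $\{W>0\}$, such that $\wG_j=G_{\eps_j}+R_j$ is nondegenerate. We take $\|R_j\|_{C^m}\leq1/m$ and $|R_j|\leq\Delta W/4$. Then
\begin{equation}\label{gap}
\wG_{j+1}-\wG_j\geq\tfrac12\Delta W\geq0.
\end{equation}

{\it Claim: if $m$ is large, every broken solution from $\wG_j$ to $\wG_{j+1}$ with energy less than $w(\eps_j)\Delta/2$ is the constant cylinder over an element of $S$.}

Suppose not. We get a sequence $m\to\infty$, indices $j=j(m)$ and broken solutions $u_m$ violating the claim. Passing to a subsequence, assume that $\eps_j\to\eps$. The Hamiltonians in the equations solved by the components of $u_m$ converge in $C^\infty$ to $G_\eps$, uniformly in $s$. The energies tend to zero, so $u_m$ has no spheres for large $m$.

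Let $\mathcal L_m$ be the set of loops $u(s,\cdot)$, where $s\in\R$ and $u$ runs over the cylinders in $u_m$, together with their asymptotic trajectories. It is connected in the $C^0$ topology.

We show that $\mathcal L_m$ is eventually contained in any given $C^0$ neighborhood of the set of $1$-periodic trajectories of $G_\eps$. Take any sequence of cylinders from the $u_m$ and translate them arbitrarily in $s$. By \eqref{geo}, the integrals $\iint|\partial_su|^2$ tend to zero. So no bubbling occurs, and a subsequence converges in $C^\infty_{loc}$ to a solution of the Floer equation of $G_\eps$ with $\partial_su=0$. This limit is a $1$-periodic trajectory of $G_\eps$, as required.

By compactness there is $\eta>0$ such that all $1$-periodic trajectories of $G_\eps$ outside $S$ belong to the open set of loops
$$
\mathcal N=\Big\{\gamma:\ \int_0^1W(t,\gamma(t))\,dt>w(\eps)+\eta\Big\}.
$$
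For $x\in S$, let $\mathcal N_x$ be a small $C^0$ ball around $x$. We choose these balls pairwise disjoint and so small that $W$ vanishes near each loop in $\mathcal N_x$ and $x$ is the only trajectory of $G_0$ in $\mathcal N_x$. They are then disjoint from $\mathcal N$. For large $m$, the connected set $\mathcal L_m$ lies either in $\mathcal N$ or in a single $\mathcal N_x$.

If $\mathcal L_m\subset\mathcal N$, we apply \eqref{geo} and \eqref{gap} to the component that solves \eqref{floer}. Since $\int\chi'=1$, the energy of $u_m$ is at least $(w(\eps)+\eta)\Delta/2$. For large $m$ this exceeds $w(\eps_j)\Delta/2$, a contradiction.

If $\mathcal L_m\subset\mathcal N_x$, then all the Hamiltonians involved equal $G_0$ near the image of $u_m$. Each component goes from $x$ to $x$ and is homotopic to the constant cylinder. By \eqref{top} its energy is zero, and by \eqref{geo} it is constant. So $u_m$ does not violate the claim, again a contradiction. This proves the claim.

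The constant cylinder over a nondegenerate trajectory is a regular solution of energy zero. Hence \eqref{step} follows from the claim and (F4).
\end{proof}

\subsection*{Step 2}
Fix $[a,b]$ and a positive multiple $n$ of $k$. Choose smooth nondecreasing surjections $\alpha,\beta:[0,1]\to[0,1]$, with $\alpha'$ supported in $(0,1/2)$ and $\beta'$ supported in $(1/2,1)$. Define
\begin{align*}
G_\eps(t,x)&=n\,\alpha'(t)\,H_\eps(n\alpha(t),x),\\
F_\eps(t,x)&=G_\eps(t,x)+\beta'(t)\,H_\eps(\beta(t),x).
\end{align*}
These Hamiltonians generate $f_\eps^n$ and $f_\eps^{n+1}$, and
\begin{equation}\label{c}
|F_\eps-G_\eps|\leq c:=\max\beta'\cdot\max_{\eps\in[a,b]}\max|H_\eps|\qquad\text{for }\eps\in[a,b].
\end{equation}
The constant $c$ does not depend on $n$.

Both families are affine in $\eps$, with nonnegative derivative. Their $1$-periodic trajectories are reparametrizations of the $n$-periodic and $(n+1)$-periodic trajectories of $H_\eps$, respectively. The integral of $\partial_\eps G_\eps$ or $\partial_\eps F_\eps$ along one of them is the integral of $V$ along the corresponding trajectory of $H_\eps$.

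Let $S_G$ and $S_F$ be the sets of $1$-periodic trajectories of $G_\eps$ and $F_\eps$ that come from $\Gamma$. They are hyperbolic and independent of $\eps$. Let $x\in S_G$ be the one that starts at $p$. We record two facts.
\begin{itemize}
\item[(a)] All elements of $S_G$ have the parity of $x$. Indeed, the linear maps $Df^n(f^i(p))$ are conjugate to each other.
\item[(b)] No element of $S_F$ has the type of $x$. If $k\geq2$, then $k$ does not divide $n+1$, so $S_F$ is empty. If $k=1$ and $\mu$ is the index of the trajectory of $p$ under $H$, then by (I1) the index of $x$ is $n\mu$ and that of the single element of $S_F$ is $(n+1)\mu$. These differ modulo $2N$ because $p$ is admissible.
\end{itemize}

Let $w$ be any continuous function on $[a,b]$ with $0<w<v_n$, and put
$$
L=\frac18\int_a^bw(\eps)\,d\eps.
$$
Apply Lemma \ref{steps} to $(G_\eps,S_G)$ and to $(F_\eps,S_F)$, with this $w$ and the same large $m$. We obtain Hamiltonians $\wG_j$ and $\wF_j$.

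As $m\to\infty$, the sum $\sum_{j<m}w(\eps_j)\Delta/2$ tends to $4L$ and its terms tend uniformly to zero. So for large $m$ there are indices $0<j_1<j_2<m$ such that the sum over each of the three ranges
$$
0\leq j<j_1,\qquad j_1\leq j<j_2,\qquad j_2\leq j<m
$$
is at least $L$. Composing the continuation maps of Lemma \ref{steps} over these ranges, we get chain maps
$$
CF(\wG_0)\xrightarrow{\ A_1\ }CF(\wG_{j_1})\xrightarrow{\ A_2\ }CF(\wG_{j_2})\xrightarrow{\ A_3\ }CF(\wG_m)
$$
and $B:CF(\wF_{j_1})\to CF(\wF_{j_2})$.

Each factor of these maps preserves the type. By \eqref{step}, on a type that does not occur in $S$, the $j$-th factor is divisible by $T^{w(\eps_j)\Delta/2}$. Using (a) and (b), and multiplying over each range, we obtain:
\begin{itemize}
\item[(P1)] $A_1y\equiv0$ and $A_3y\equiv0$ modulo $T^L$ whenever $y$ has parity opposite to that of $x$;
\item[(P2)] $By\equiv0$ modulo $T^L$ whenever $y$ has the type of $x$.
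\end{itemize}
Also by \eqref{step}, each factor of $A_3A_2A_1$ sends $x$ to $\pm x$ up to terms with positive powers of $T$. Therefore:
\begin{itemize}
\item[(P3)] $\langle A_3A_2A_1x,x\rangle$ is a unit of $\Lambda_0$.
\end{itemize}

By \eqref{c} and the bounds $|\wG_j-G_{\eps_j}|\leq1/2$ and $|\wF_j-F_{\eps_j}|\leq1/2$,
$$
\wG_{j_1}\ \leq\ \wF_{j_1}+c+1\ \leq\ \wF_{j_2}+c+1\ \leq\ \wG_{j_2}+2c+2.
$$
Let $\sigma$ and $\sigma'$ be the continuation maps for the first and the last inequality. By (F2) and (F3), both $\sigma'B\sigma$ and $T^{2c+2}A_2$ are homotopic to the continuation map from $\wG_{j_1}$ to $\wG_{j_2}+2c+2$. So there is a $\Lambda_0$-linear map $D$, which changes the parity, such that
\begin{equation}\label{factor}
T^{2c+2}A_2=\sigma'B\sigma+\partial D+D\partial.
\end{equation}

\subsection*{Step 3}
Let $z=A_1x$, which has the type of $x$. Apply \eqref{factor} to $z$, then apply $A_3$, and take the coefficient of $x$. Since $A_1$ and $A_3$ are chain maps, we get
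\begin{align*}
T^{2c+2}\langle A_3A_2A_1x,x\rangle={}&\langle A_3\sigma'B\sigma z,x\rangle\\
&+\langle\partial A_3Dz,x\rangle+\langle A_3DA_1\partial x,x\rangle.
\end{align*}

The three terms on the right are divisible by $T^L$. For the first, $\sigma z$ has the type of $x$, so (P2) applies. For the second and the third, $Dz$ and $\partial x$ have parity opposite to that of $x$, so (P1) applies to $A_3Dz$ and to $A_1\partial x$. By (P3), the left-hand side is $T^{2c+2}$ times a unit. Therefore $L\leq2c+2$, that is,
$$
\int_a^bw(\eps)\,d\eps\leq16(c+1).
$$

The positive lower semicontinuous function $v_n$ is the increasing pointwise limit on $[a,b]$ of continuous functions $w$ with $0<w<v_n$. By monotone convergence,
$$
\int_a^bv_n(\eps)\,d\eps\leq16(c+1).
$$
As $c$ is independent of $n$, Proposition \ref{main} is proved. \hfill$\square$

\section{Example of a parameter without homoclinic points}

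Consider the unit sphere $S^2\subset\R^3$ with its area form, and the autonomous Hamiltonian $H(x,y,z)=x^2-y^2$. Its time-one map $f$ has hyperbolic fixed points at the poles $p=(0,0,1)$ and $-p$. Both are admissible, since $S^2=\CP^1$. Choose $V$ as in \eqref{V}, independent of time, with $K=\T\times B$ for a small closed disk $B$ centered at $p$.

The level $\{H=0\}$ consists of four half great circles, each joining the two poles. Thus every separatrix of $p$ ends at $-p$, and $p$ has no homoclinic point for $f_0=f$. So the conclusion of Theorem \ref{almost} may fail for some parameters.

For small $\eps\neq0$, the saddle near $-p$ has critical value $\eps V(-p)+O(\eps^2)\neq0$. Then $p$ is the only critical point of $H_\eps$ on the level $\{H_\eps=0\}$, and its separatrices form two homoclinic loops, in agreement with Theorem \ref{almost}. However, $f_\eps$ is the time-one map of a flow on a surface, so $h(f_\eps)=0$ by Young's theorem \cite{Young}. The homoclinic points given by Theorem \ref{almost} therefore need not be transverse, and the further perturbation of Lemma \ref{transverse} is needed to obtain positive entropy.

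\end{document}
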